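\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\gw}[1]{\langle #1\rangle}

\title{Disjoint Lagrangian spheres in quartic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth quartic hypersurface of complex dimension $n\ge 6$ contains at most $8b_n+26$ pairwise disjoint Lagrangian spheres. The same holds for double sextics and for complete intersections of type $(2,3)$ and $(2,2,2)$. The substance is in odd dimensions, where we use counts of lines and conics to extract self-orthogonal codes from the homological relations among the spheres.
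\end{abstract}

\maketitle
\thispagestyle{empty}

Smoothing a projective variety with $N$ nodes produces a symplectic manifold with $N$ pairwise disjoint Lagrangian spheres. For hypersurfaces of given degree and dimension, the number of nodes is limited by Hodge theory \cite{Varchenko}. It is an old question what limits the number of spheres, which need not come from any degeneration \cite{Biran}, \cite[Sec.~1]{Seidel}. In even complex dimension $n$, a Lagrangian sphere has self-intersection $\pm2$, so disjoint spheres are independent in homology and there are at most $b_n$ of them. In odd dimension, topology gives no bound. Entov and Polterovich \cite{EP} obtained one for spheres with nonzero Floer homology, when the quantum cohomology is semisimple. Seidel \cite{Seidel} obtained one for Liouville manifolds with a dilation, and Li \cite{Li} extended his method to show that spheres are homologically nontrivial in some further affine varieties. In the other direction, Keating, Smith and Wemyss \cite[Prop.~6.11]{KSW} have found a compact symplectic 6-manifold with infinitely many disjoint Lagrangian spheres. Neither bound reaches the quartics:

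\vspace{2mm}
\begin{center}
\begin{tabular}{|c||c|c|}
\hline
 & source of a bound & for quartic hypersurfaces \\
\hline\hline
closed & semisimplicity \cite{EP} & quantum cohomology has nilpotents \cite{Beauville} \\
\hline
affine & dilation \cite{Seidel} & no dilation in characteristic zero \cite[Sec.~2]{Seidel} \\
\hline
\end{tabular}
\end{center}
\vspace{2mm}

Here we prove that a quartic of dimension $n\ge 6$ contains at most $8b_n+26$ disjoint Lagrangian spheres (Theorem \ref{main}). No assumption is made on their homology classes. A homological relation among the spheres is the boundary of a chain, and two such chains meet in a surface, whose degree is an integer. We will compute this degree from the WDVV equations, and find that each sphere, with boundedly many exceptions, contributes to it with a non-integral coefficient. This is only possible if there are few relations.

The argument applies to four families of Fano manifolds. They have $c_1=(n-2)H$, where $H$ is the hyperplane class, which we also take as the class of the symplectic form. We list them with their degree $d=\int H^n$ and three further numbers.

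\vspace{2mm}
\begin{center}
\begin{tabular}{|l||c|c|c|c|}
\hline
$X$ & $d$ & $a_0$ & $\mu$ & $\nu$\\
\hline\hline
double cover of $\PP^n$ branched in a sextic & 2 & 120 & 1728 & 6\\
\hline
quartic in $\PP^{n+1}$ & 4 & 24 & 256 & 4\\
\hline
intersection of a quadric and a cubic in $\PP^{n+2}$ & 6 & 12 & 108 & 3\\
\hline
intersection of three quadrics in $\PP^{n+3}$ & 8 & 8 & 64 & 2\\
\hline
\end{tabular}
\end{center}
\vspace{2mm}

Let us recall what we need about these manifolds. {\em Until Theorem \ref{main}, we assume $n=2h+1$ with $h\ge3$.} The integral cohomology of $X$ is torsion free, and its even rational cohomology is spanned by the powers of $H$. The quantum product $H*H^j$ equals $H^{j+1}$ for $j<n-3$, and
\begin{equation}\label{QH}
\begin{aligned}
H*H^{n-3}&=H^{n-2}+a_0q, & H*H^{n-2}&=H^{n-1}+a_1qH,\\
H*H^{n-1}&=H^{n}+a_1qH^2, & H*H^{n}&=a_0qH^3.
\end{aligned}
\end{equation}
Hence $H^{*(n+1)}=\mu qH^3$, with $\mu=2(a_0+a_1)$. For equations of degrees $d_j$ in variables of weights $w_i$, one has $a_0=\prod d_j!/\prod w_i!$ and $\mu=\prod d_j^{d_j}/\prod w_i^{w_i}$; see \cite{Beauville}, and \cite{Prz,CCLT} for the double cover. We put
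\begin{equation}\label{sM}
s=\frac{a_0}{d},\qquad M=\frac{a_0+a_1}{d},\qquad\text{so that}\qquad \frac sM=\frac{2a_0}{\mu}=\frac1\nu\Big(1-\frac1\nu\Big).
\end{equation}

\vspace{2mm}

Now fix disjoint Lagrangians $L_1,\dots,L_N\subset X$, each diffeomorphic to the standard sphere. We use the surgery of Smith and Thomas \cite[Secs.~2, 3]{ST}. A neighborhood of $L_i$ is identified with a neighborhood of the vanishing cycle in $\{z_0^2+\dots+z_n^2=t\}$. Letting $t$ vary, we obtain a Lefschetz fibration $\mathcal X$ over a small disk, with smooth fibers $X_t\cong X$, whose central fiber $X_0$ has $N$ nodes. Let $Y$ be the blowup of $X_0$ at the nodes. In $Y$, the sphere $L_i$ has been replaced by a quadric $Q_i$ of complex dimension $2h$, with normal bundle $\mathcal O(-1)$. Write $E_i$ for its class. The class $H$ induces an integral class on $Y$ which vanishes near the $Q_i$. The manifold $Y$ has a symplectic form of class $H-\epsilon\sum E_i$, for small $\epsilon>0$, and
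$$c_1(Y)=(n-2)\Big(H-\sum E_i\Big),\qquad \int H^n=d,\qquad \int E_i^n=2.$$

We take complex coefficients, identify homology with cohomology, and say a class in $H^{2j}(Y)$ has codimension $j$. We write
$$\ell=H^{n-1}/d,\qquad e_i=-E_i^{n-1}/2,\qquad f_i=\ell-e_i.$$
Thus $e_i$ is the class of a line in $Q_i$. Let $\Lambda_i^\pm$ be the classes of the two families of $h$-planes in $Q_i$. The primitive cohomology of $Q_i$ is spanned by
$$\pi_i=\tfrac12(\sqrt{-1})^h(\Lambda_i^+-\Lambda_i^-),\qquad \int_{Q_i}\pi_i^2=\tfrac12.$$
Let $y_i$ be the pushforward of $\pi_i$ to $Y$. It restricts to zero on every quadric, including $Q_i$. Finally, let $P\subset H^{\mathrm{even}}(Y)$ be the orthogonal complement of the subring generated by $H$ and the $E_i$. The pairing on this subring is nondegenerate, so $P$ is a complement to it, and a module over it.

\begin{lemma}\label{cohomology}
The space $P$ is concentrated in codimensions $h$ and $h+1$, and $P^{h+1}$ is spanned by the $y_i$. A class $C\in P^h$ restricts on $Q_i$ to a multiple $C_i\pi_i$. For suitable orientations of the $L_i$, the map $C\mapsto(C_i)$ identifies $P^h$ with the space of relations
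$$R=\Big\{(C_i)\in\CC^N \;\Big|\; \sum C_i[L_i]=0\Big\}.$$
There is a homomorphism $\lambda:R\cap\Z^N\to\Q$ such that, for $C,C'\in R\cap \Z^N$,
\begin{equation}\label{integrality}
\kappa(C,C'):=\int H\,C\,C'\ \in\ \Z-(-1)^h\,\frac{\lambda(C)\lambda(C')}{d}.
\end{equation}
\end{lemma}

\begin{proof}
A class in $P^j$ has primitive restriction to each $Q_i$. If these restrictions vanish, the class comes from $H^{2j}(Y,\bigcup Q_i)=H^{2j}(X,\bigcup L_i)$. For $0<j\ne h+1$ this group is spanned by $H^j$, so the class is zero. Hence $P^j=0$ for $j\neq h,h+1$, and $P^h$ injects into $\CC^N$. As $\int Cy_i=C_i/2$, the $y_i$ span the dual space $P^{h+1}$.

Let $X^\circ$ be the complement of tubular neighborhoods of the $L_i$, which we also regard as a subset of $Y$. The sequence
$$H^{n-1}(X^\circ;\Z)\longrightarrow \Z^N\longrightarrow H^n(X;\Z)$$
is exact, where the first map evaluates on the meridian spheres, and the second sends $(C_i)$ to $\sum C_i[L_i]$. The $i$-th boundary component of $X^\circ$ is the unit cotangent bundle of $L_i$. Since $n$ is odd, its $H^{n-1}$ is $\Z$, detected on the meridian. It is also a circle bundle over $Q_i$, and by the Gysin sequence $\Lambda_i^\pm$ pull back to opposite generators. We orient $L_i$ so that $\Lambda_i^+$ is positive on the meridian. Then $P^h$ maps into $R$.

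Conversely, an integral relation $(C_i)$ lifts to $c\in H^{n-1}(X^\circ;\Z)$. By Mayer--Vietoris, $c$ extends to $\tilde c\in H^{n-1}(Y;\Q)$ with restrictions $C_i(\Lambda^+_i-\Lambda_i^-)/2$. Make these choices linearly, and put $\lambda=\int\tilde c\,H^{h+1}$. Then $(\sqrt{-1})^h(\tilde c-\lambda H^h/d)$ is the required element of $P^h$. Since $H$ comes from $H^2(X^\circ,\partial X^\circ;\Z)$, the number $\int H\tilde c\,\tilde c'=\int_{X^\circ}Hcc'$ is an integer, which gives \eqref{integrality}.
\end{proof}

From now on we identify $R$ with $P^h$. The support of $C\in R$ is the set of $i$ with $C_i\neq0$. Note that $HC$ is a combination of the $y_i$, that $E_iC=C_iy_i$, and that $H^2C=0$. We want to compare $\kappa$ with the standard form $\delta(C,C')=\sum C_iC'_i$.

\vspace{2mm}

We write $\gw{u_1,\dots,u_m}_\beta$ for the genus zero Gromov--Witten invariants of $Y$, where we do not distinguish classes $\beta$ which differ by torsion. They satisfy the Kontsevich--Manin axioms \cite{FO,Hirschi}. They vanish when no stable map meets cycles representing the insertions, and are given by the ordinary count when those which do are regular and have no automorphisms. The WDVV equation says that, for any list $\Gamma$ of further insertions, the sum
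$$(u_1,u_2\,|\,u_3,u_4\,;\Gamma)_\beta:=\sum\gw{u_1,u_2,\Gamma',\phi}_{\beta'}\,\gw{\phi^\vee,u_3,u_4,\Gamma''}_{\beta''}$$
is symmetric in $u_1,\dots,u_4$. Here $\beta'+\beta''=\beta$ and $\Gamma'\sqcup\Gamma''=\Gamma$, and $\phi,\phi^\vee$ run through dual bases. All our insertions are even, so we may let $\phi$ run through the $H^j$, the $E_i^j$ with $0<j<n$, and a basis of $P$.

We call $H\cdot\beta$ the {\em degree} of an invariant. The {\em weight} of a class is its codimension minus one. The total weight of the insertions of a nonzero invariant is $n-3+c_1(\beta)$, which is $2n-5$ for $\beta=\ell$ and $n-3$ for $\beta=f_i$. A class in $R$ has weight $(n-3)/2$. We say that an invariant {\em touches} $Q_i$ if $E_i\cdot\beta\ne0$, or if one of its insertions is pushed forward from $Q_i$.

Fix a tame almost complex structure $J$ on $Y$ which is the standard integrable one near the quadrics, and is generic elsewhere. A holomorphic sphere not contained in a quadric must leave these neighborhoods, since they blow down into $\CC^{n+1}$. So all simple such spheres are regular \cite[Ch.~3]{MS}.

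\begin{lemma}\label{vanishing}
An invariant of degree $\le0$ vanishes unless $\beta=me_i$ with $m\ge 0$. If $m>0$, it depends only on the restrictions of its insertions to $Q_i$.

A nonzero invariant of degree one touches at most one quadric. If it touches $Q_i$, then $E_i\cdot\beta\le1$, and its insertions which are powers of $H$, or classes $C\in R$ with $C_i=0$, have total weight at most $n-3$.
\end{lemma}

\begin{proof}
A nonconstant sphere not contained in a quadric has positive area and meets each quadric nonnegatively, so has positive degree. This gives the first statement.

It also shows that a stable map of degree one has exactly one such component. This component is simple, of class $\ell-\sum m_ie_i$ with $m_i\ge0$, and so moves in a manifold of complex dimension $n-3+(n-2)(1-\sum m_i)$. Thus $\sum m_i\le1$. Suppose the invariant touches $Q_i$, and represent any insertion pushed forward from a quadric by cycles in that quadric. Then $m_i=1$, the component varies in dimension $n-3$, and all other nonconstant components lie in $Q_i$. The insertions listed restrict to zero on $Q_i$, so can be represented by cycles disjoint from it, which our component must meet. For generic cycles this is impossible if their total weight exceeds $n-3$.
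\end{proof}

\begin{lemma}\label{comparison}
The invariants of $Y$ in class $\ell$ whose insertions are powers of $H$ agree with those of $X$. In particular,
\begin{gather*}
\gw{\pt,H,H^{n-3}}_\ell=\gw{\pt,H^2,H^{n-4}}_\ell=a_0,\\
\gw{\ell,H^2,H^{n-3}}_\ell=a_0+a_1,\qquad \gw{H^2,H^{n-2},H^{n-2}}_\ell=2a_1d.
\end{gather*}
\end{lemma}

\begin{proof}
Represent the insertions by generic cycles in $X^\circ$. Their total weight is $2n-5>n-3$. By the previous proof, the stable maps of degree one which meet them are finitely many regular spheres disjoint from the quadrics. Extend $J$ to $\mathcal X$, so that it is standard near the nodes and the projection is holomorphic. By Gromov compactness, as $t\to0$ the constrained spheres of degree one in $X_t$ converge to stable maps to $X_0$. The nonconstant components of a limit lift to $Y$, so there is only one, and it is among the spheres just described. Conversely, each of these deforms uniquely to $X_t$, with the same sign. The values are read off from \eqref{QH}.
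\end{proof}

The three-point invariants of degree zero define an associative product $\circ$ on $H^*(Y)[p_1,\dots,p_N]$, where the variable $p_i$ records the class $e_i$ and has codimension $n-2$. We extend all invariants by the rule $\gw{p_iu,\dots}_\beta=\gw{u,\dots}_{\beta-e_i}$. The following consequence of Lemma \ref{vanishing} will be used without comment. Suppose that on each quadric, some insertion of a degree zero invariant restricts to zero. Then the invariant vanishes, unless it is a classical triple intersection.

\begin{lemma}\label{local}
Write $E,e,p$ for $E_i,e_i,p_i$. Then $E^{\circ j}=E^j$ for $j\le n-2$, and
$$E\circ E^{n-2}=-2e+2pE,\qquad E\circ e=-\pt-pE^2.$$
For $C,C'\in R$ we have $E_i\circ C=C_iy_i$ and
$$C\circ C'=\kappa(C,C')\,\ell-\sum_iC_iC'_i\,\zeta_i,\qquad\text{where }\ \zeta_i:=\tfrac12(e_i+p_iE_i).$$
\end{lemma}

\begin{proof}
Corrections to the cup product are pushed forward from the quadrics, so only occur in products of codimension at least $n-1$. In codimensions $n-1$ and $n$ they come from lines, and are multiples of $pE$ and $pE^2$ respectively. Lines in $Q_i$ are regular in $Y$, as $\mathcal O_{\PP^1}(-1)$ has no cohomology. On $Q_i$, the class $e$ restricts to minus a point, and $E^{n-2}$ to minus twice a line. One line of $Q_i$ passes through a given point and meets a general line. So $\gw{e,E^{n-2}}_e=2$, which gives the first display.

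The classical part of $C\circ C'$ follows from $\int E_iCC'=C_iC'_i/2$. By associativity, $E_i\circ(C\circ C')=C_i\,y_i\circ C'$ does not involve $p_i$. Since $E\circ(e+pE)=-\pt$, the coefficients of $e_i$ and $p_iE_i$ must be equal.
\end{proof}

Next we trade constraints on a quadric for changes in the curve class. The corresponding use of WDVV for the blowup of a smooth point is due to Gathmann \cite{Gathmann}.

\begin{lemma}\label{trading}
Let $u,v$ be classes of positive codimension which restrict to zero on $Q_i$. Then
$$\gw{\zeta_i,u,v}_\ell=\gw{u,v}_{f_i},\qquad \gw{e_i,e_i,u,v}_{\ell+e_i}=\gw{u,v}_{f_i}.$$
Moreover $\gw{H^{n-2}}_{f_i}=\gw{H^2,H^{n-3}}_{f_i}=a_0$.
\end{lemma}

\begin{proof}
We drop the index $i$, and put $\gamma=\gw{u,v}_f$. An invariant in class $\ell$ with an insertion $E$ vanishes by the divisor axiom. So the equation $(E,E^{n-2}\,|\,u,v)_\ell=(E,u\,|\,E^{n-2},v)_\ell=0$ reads $\gw{e,u,v}_\ell=\gamma$. This gives the first formula.

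For $x,x'$ in the $\CC[p]$-span of the positive powers of $E$, put $T(x,x')=\sum_m\gw{x,x',u,v}_{\ell+me}\,p^m$. The equations for $(x,x'\,|\,x'',u\,;v)$ say that $T(x\circ x',x'')$ is symmetric. So $T(E^{\circ j},E^{\circ k})$ depends only on $j+k$; call it $t_{j+k}$. We may assume that $u,v$ have total weight $n-3$. Then $t_2=\gamma/p$ and $T(E,e)=0$, whence $t_n=2\gamma$. Lemma \ref{local} gives $E^{\circ(n+1)}=4pE^{\circ3}$, so $t_{2n-2}=4pt_n=8p\gamma$. Since $e=pE-E^{\circ(n-1)}/2$, we get the second formula:
$$T(e,e)=p^2t_2-pt_n+t_{2n-2}/4=p\gamma.$$

Finally, $(E,e\,|\,H,H^{n-3})_\ell=0$ and $(E,E\,|\,H,H^{n-3})_f=0$ read
$$a_0+\gw{E^2,H,H^{n-3}}_f=0,\qquad \gw{E^2,H,H^{n-3}}_f+\gw{H^{n-2}}_f=0,$$
while $(H,H\,|\,H^{n-3},E)_f=(H,H^{n-3}\,|\,H,E)_f$ reads $\gw{H^2,H^{n-3}}_f=\gw{H^{n-2}}_f$.
\end{proof}

Define two more symmetric forms on $R$ by
$$\alpha=s\delta-M\kappa,\qquad w=\alpha-s\kappa.$$

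\begin{lemma}\label{two}
For $C,C'\in R$ and $y\in P^{h+1}$,
\begin{gather*}
\gw{H^{n-2},C,y}_\ell=-a_0\textstyle\int Cy,\qquad \gw{\ell,C,C'}_\ell=\alpha(C,C'),\\
\gw{H^2,H^{n-2},C,C'}_\ell=d\,w(C,C').
\end{gather*}
The invariants $\gw{H^j,H^k,C}_\ell$ with $j,k\ge2$ vanish, as does $\gw{H^2,H^{n-2},C,H^h}_\ell$. If $C_i=0$, then $\gw{H^h,C}_{f_i}=0$.
\end{lemma}

\begin{proof}
Since $H^2C=0$, both $(H^2,H^{n-4}\,|\,C,y)_\ell$ and $(H^2,H^{n-3}\,|\,C,C')_\ell$ vanish. By Lemmas \ref{comparison}--\ref{trading}, they equal
$$\gw{H^{n-2},C,y}_\ell+a_0\textstyle\int Cy\qquad\text{and}\qquad d\gw{\ell,C,C'}_\ell+(a_0+a_1)\kappa(C,C')-a_0\delta(C,C').$$
For any class $u$, the equation $(H,H\,|\,H^{n-2},C\,;u)_\ell=(H,H^{n-2}\,|\,H,C\,;u)_\ell$ reads
\begin{equation}\label{move}
\gw{H^2,H^{n-2},C,u}_\ell=\gw{H^{n-1},C,u}_\ell+\gw{H^{n-2},HC,u}_\ell.
\end{equation}
Taking $u=C'$ gives the third formula.

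In $\gw{H^j,H^k,C}_\ell$ we may assume $j+k=n-1+h$, so that $H^{j+k-1}=0$. Then $(H^{j-1},H\,|\,H^k,C)_\ell=(H^{j-1},H^k\,|\,H,C)_\ell$ identifies it with $\gw{H^{j-1},H^k,HC}_\ell$. This vanishes by Lemma \ref{vanishing}, as $HC$ is a combination of the $y_i$. For $u=H^h$, it follows that both terms on the right of \eqref{move} vanish, the second again by Lemma \ref{vanishing}. The last statement is the equation $(H^{h-1},H\,|\,C,E_i)_{f_i}=(H^{h-1},C\,|\,H,E_i)_{f_i}$.
\end{proof}

\vspace{2mm}

The unknowns are now the form $\kappa$ and the forms
$$B_i(C,C'):=\gw{C,C'}_{f_i},$$
which count lines through the $i$-th node. We first show that, after discarding some spheres, they are all diagonal. Let $g$ be the dimension of the span of the $[L_i]$. This span is isotropic, so $g\le b_n(X)/2$.

\begin{lemma}\label{diagonal}
There are disjoint sets of indices $I_0,T_1,T_2,T_3,T_4$, with union $I$, and a subspace $R'\subset R$ cut out by at most one rational linear equation, with the following properties.
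\begin{enumerate}
\item $|I_0|\ge N-10(g+1)$.
\item For $i\in I_0$ and each $t$, some $c(i,T_t)\in R'$ is supported in $\{i\}\cup T_t$ and has $i$-th coordinate $1$.
\item There are numbers $\kappa_j\in\Q$ and $B_{ji}$ such that, for $C\in R'$ and $C'\in R$ supported in $I$, and $i\in I$ outside both supports,
$$\kappa(C,C')=\sum_j\kappa_jC_jC'_j,\qquad B_i(C,C')=\sum_jB_{ji}C_jC'_j.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For four relations with pairwise disjoint supports, Lemmas \ref{local} and \ref{two} give
$$(A,A'\,|\,C,C')_\ell=-2M\kappa(A,A')\kappa(C,C').$$
Hence $\kappa(A,A')\kappa(C,C')=\kappa(A,C)\kappa(A',C')$. Suppose there are $A,A'$ with disjoint supports and $\kappa(A,A')\neq0$. The relations supported in a given set are spanned by rational ones with at most $g+1$ nonzero coordinates, so we may take $A,A'$ of this kind. Discard the indices in their supports, and let $R'$ be the kernel of $\kappa(A,\cdot)$. If there are no such $A,A'$, discard nothing and let $R'=R$. In either case, on the set $I_1$ of remaining indices,
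\begin{equation}\label{disjoint}
C\circ C'=0\quad\text{whenever $C\in R'$ and $C'\in R$ have disjoint supports.}
\end{equation}

The images $v_i$ of the coordinate vectors in $\CC^N/R'$ span a space of dimension at most $g+1$. For $F\subset I_1$, let $r(F)$ be the rank of $(v_i)_{i\in F}$. Choose $I_2\subset I_1$ maximizing $|I_2|-8r(I_2)$. Then $|I_2\setminus F|\ge8(r(I_2)-r(F))$ for all $F\subset I_2$. By Edmonds' base packing theorem \cite{Edmonds}, this is exactly the condition for $I_2$ to contain eight disjoint sets $T_1,\dots,T_8$, each indexing a basis of the span of $(v_i)_{i\in I_2}$. Let $I_0$ be the rest of $I_2$. Then
$$|I_0|=|I_2|-8r(I_2)\ge|I_1|-8(g+1)\ge N-10(g+1).$$
For $i\in I_2\setminus T_t$, expanding $v_i$ in the basis $T_t$ defines a rational vector $c(i,T_t)\in R'$. We have (1) and (2).

Let $i\in I$. Suppose $C\in R'$ and $C'\in R$ have disjoint supports in $I_2$, avoiding $\{i\}\cup T_7\cup T_8$. Put $C''=c(i,T_7)$ and $C'''=c(i,T_8)$. By \eqref{disjoint} and Lemmas \ref{local}--\ref{two},
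$$0=(C,C''\,|\,C',C''')_\ell=(C,C'\,|\,C'',C''')_\ell=\kappa(C'',C''')\,\alpha(C,C')-B_i(C,C').$$
Here $\alpha(C,C')=0$ by \eqref{disjoint}. So $B_i$, like $\kappa$, vanishes on such pairs.

Now let $C,C'$ be as in (3). We have $C=\sum C_j\,c(j,T_5)$, while $C'-\sum C'_j\,c(j,T_6)$ is a relation supported in $T_6$. Expanding, we obtain (3), with $\kappa_j$ and $B_{ji}$ the values of $\kappa$ and $B_i$ on the pair $c(j,T_5),c(j,T_6)$.
\end{proof}

The forms $\alpha$ and $w$ are then diagonal in the same sense, with entries $\alpha_j=s-M\kappa_j$ and $w_j=\alpha_j-s\kappa_j$. To constrain these numbers, we turn to invariants with four insertions from $R$.

Let $C,D\in R'$ have disjoint supports in $I$, so that $C\circ D=0$. For an array of numbers $F_{jk}$, we abbreviate
$$[F_{jk}]:=\sum_{j,k}C_j^2D_k^2F_{jk}.$$
If $[F_{jk}]=0$ for all such $C,D$, then $F_{jk}=0$ for all distinct $j,k\in I_0$. Indeed, we may polarize in $C$ and in $D$, and substitute $c(j,T_1),c(j,T_2)$ for the two copies of $C$, and $c(k,T_3),c(k,T_4)$ for those of $D$. This uses only vectors which vanish at every other index of $I_0$.

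Define $C^\sharp,D^\sharp\in R$ by requiring, for all $y\in P^{h+1}$,
$$\textstyle\int C^\sharp y=\gw{C,D,D,y}_\ell,\qquad \int D^\sharp y=\gw{C,C,D,y}_\ell.$$
By Lemma \ref{vanishing}, they are supported in the union of the supports of $C$ and $D$. For $k$ in the support of $D$, the equation $(E_k,D\,|\,C,D\,;C)_\ell=(E_k,C\,|\,D,D\,;C)_\ell$ reads
$$D_k\gw{y_k,C,D,C}_\ell=\gw{E_k,C,C,D\circ D}_\ell=-\tfrac12D_k^2B_k(C,C),$$
since by the divisor axiom only the term $p_kE_k$ of $D\circ D$ contributes. So $D^\sharp_k=-D_kB_k(C,C)$, and symmetrically for $C^\sharp$. Consequently, if $F$ is $\kappa$, or $w$, or $B_i$ with $i\in I$ outside the two supports, and $F_j$ are its diagonal entries, then
\begin{equation}\label{sharp}
F(C,C^\sharp)=-[F_jB_{kj}],\qquad F(D,D^\sharp)=-[F_kB_{jk}].
\end{equation}

\begin{lemma}\label{lines}
For distinct $j,k\in I_0$,
\begin{equation}\label{first}
(1-\kappa_j)B_{kj}+\kappa_kB_{jk}=\kappa_j\alpha_k.
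\end{equation}
\end{lemma}

\begin{proof}
We compute $K:=\gw{H^2,C,C,D,D}_\ell$ twice. From $(H,H\,|\,C,D\,;C,D)_\ell=(H,C\,|\,H,D\,;C,D)_\ell$ we get
\begin{equation}\label{K}
K=\kappa(C,C^\sharp)+\kappa(D,D^\sharp)=-[\kappa_jB_{kj}+\kappa_kB_{jk}].
\end{equation}
From $(H,H\,|\,C,C\,;D,D)_\ell=(H,C\,|\,H,C\,;D,D)_\ell$ we get
$$K+\gw{C\circ C,D,D}_\ell=2\kappa(C,C^\sharp),\qquad\text{that is,}\qquad K+[\kappa_j\alpha_k-B_{kj}]=-2[\kappa_jB_{kj}].$$
Now subtract.
\end{proof}

\begin{lemma}\label{conics}
For distinct $i,j,k\in I_0$,
\begin{equation}\label{second}
B_{ji}B_{ki}-B_{ji}B_{kj}-B_{ki}B_{jk}=w_jw_k+(w_j+2M\kappa_j)B_{kj}+(w_k+2M\kappa_k)B_{jk}.
\end{equation}
\end{lemma}

\begin{proof}
Take $C,D$ as above with $C_i=D_i=0$, and write $E,e,f$ for $E_i,e_i,f_i$. We will find three equations for the two counts of conics
$$G=\gw{\pt,C,C,D,D}_{2\ell},\qquad G'=\gw{E^2,C,C,D,D}_{2\ell-e}.$$
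In all three, $\Gamma=(C,D)$. A factor of degree zero vanishes if it contains both $C$ and $D$, or contains one of them along with $E$, $e$, $H^2$ or $H^{n-2}$. So the only term with a factor of degree zero comes from the $\circ$-product of the first two entries on the left-hand side. All other terms are products of two invariants of degree one.

The first equation is
$$(H^2,H^{n-2}\,|\,C,D\,;\Gamma)_{2\ell}=(H^2,C\,|\,H^{n-2},D\,;\Gamma)_{2\ell}.$$
On the left, $H^2\circ H^{n-2}$ contributes $dG$. In the other terms, the first factor cannot touch a quadric, since $H^2$ and $H^{n-2}$ have total weight $n-2$. So both factors have class $\ell$, and $\phi$ is a power of $H$ or lies in $R$. By Lemmas \ref{comparison} and \ref{two}, the choices $\Gamma'=\emptyset,\,(C),\,(D),\,(C,D)$ contribute respectively
$$2a_1K,\qquad d\,w(C,C^\sharp),\qquad d\,w(D,D^\sharp),\qquad 0,$$
the last because $w(C,D)=0$.

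On the right, suppose that some $Q_m$ is touched by both factors. The second contains $H^{n-2}$, so by Lemma \ref{vanishing} it vanishes unless $D_m\ne0$ and $C\notin\Gamma''$. But then the first contains $H^2,C,C$ with $C_m=0$, and vanishes. So both factors have class $\ell$, and $\phi$ is a power of $H$ or lies in $P$. For $\Gamma''=\emptyset,\,(C),\,(D),\,(C,D)$, the codimension of $\phi^\vee$ must be $h+1,\,2,\,2,\,3-h$. By Lemma \ref{two} the contributions are
$$-a_0K,\qquad 0,\qquad d\,w(C,C)\,w(D,D),\qquad0.$$
As $(2a_1+a_0)/d=2M-s$, we conclude from \eqref{sharp} that
\begin{equation}\label{G1}
G=[w_jw_k+w_jB_{kj}+w_kB_{jk}]-(2M-s)K.
\end{equation}

The second equation is
$$(E,E\,|\,C,D\,;\Gamma)_{2\ell-e}=(E,C\,|\,E,D\,;\Gamma)_{2\ell-e}.$$
The numbers $E\cdot\beta'$ and $E\cdot\beta''$ are at most $1$ and sum to $1$, so one of them is zero. By the divisor axiom the right side vanishes, and on the left $\beta'=f$ and $\beta''=\ell$. The product $E\circ E$ contributes $G'$. The choice $\Gamma'=(C,D)$ contributes a multiple of $B_i(C,D)=0$. For the other choices, the second factor contains at least three of the classes $C,C,D,D$, so cannot touch $Q_i$, while the first cannot touch any other quadric. Hence $\phi$ is not a power of any $E_m$. By Lemmas \ref{trading} and \ref{two}, the choices $\Gamma'=\emptyset,\,(C),\,(D)$ contribute $sK$, $B_i(C,C^\sharp)$ and $B_i(D,D^\sharp)$. Thus
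\begin{equation}\label{G2}
G'=[B_{ji}B_{kj}+B_{ki}B_{jk}]-sK.
\end{equation}

The third equation is
$$(E,e\,|\,C,D\,;\Gamma)_{2\ell}=(E,C\,|\,e,D\,;\Gamma)_{2\ell}.$$
The product $E\circ e$ contributes $-G-G'$. In the other terms $E\cdot\beta'\neq0$, so the two classes are $f$ and $\ell+e$. As $e$ has weight $n-2$, it is inserted in the factor of class $\ell+e$. Both factors touch $Q_i$, so each contains exactly two of $C,C,D,D$. In the factor of class $f$, the class at the node is therefore a divisor, and this factor vanishes if it contains both $C$ and $D$. So there are no further terms on the left. On the right there remains
$$B_i(C,C)\,\gw{\ell-e,\,e,\,D,\,D}_{\ell+e}=-B_i(C,C)B_i(D,D),$$
by Lemmas \ref{vanishing} and \ref{trading}. Thus
\begin{equation}\label{G3}
G+G'=[B_{ji}B_{ki}].
\end{equation}

Substituting \eqref{G1}, \eqref{G2} and \eqref{K} into \eqref{G3} gives the result.
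\end{proof}

\begin{corollary}\label{values}
For all but at most four $j\in I_0$, we have $\kappa_j\in\{\frac1\nu,\,\frac12,\,1-\frac1\nu\}$.
\end{corollary}

\begin{proof}
Put
$$x_j=\kappa_j-\tfrac12,\qquad \Delta_j=\kappa_j(1-\kappa_j)-\frac sM,\qquad b_{jk}=\frac{B_{jk}-\alpha_j-s\kappa_j}{M}.$$
Equation \eqref{first}, together with the same equation with $j$ and $k$ exchanged, gives
\begin{equation}\label{solved}
B_{jk}+B_{kj}=\kappa_j\alpha_k+\kappa_k\alpha_j,\qquad (x_j+x_k)\,b_{jk}=2x_k\Delta_j.
\end{equation}
Using $w_j=\alpha_j-s\kappa_j$ and $w_j+2M\kappa_j=2s-(\alpha_j+s\kappa_j)$, we find that the left side of \eqref{second} minus the right side is
$$M^2(b_{ji}b_{ki}-b_{ji}b_{kj}-b_{ki}b_{jk})-2s\,(B_{jk}+B_{kj}-\kappa_j\alpha_k-\kappa_k\alpha_j).$$
Now suppose the rational numbers $x_i,x_j,x_k$ are all positive or all negative. Then \eqref{solved} turns \eqref{second} into
$$0=b_{ji}b_{ki}-b_{ji}b_{kj}-b_{ki}b_{jk}=\frac{-8\,x_ix_jx_k\,\Delta_j\Delta_k}{(x_i+x_j)(x_i+x_k)(x_j+x_k)}.$$
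So among the indices with $\Delta_j\ne0$, at most two have $x_j>0$, and at most two have $x_j<0$. By \eqref{sM}, $\Delta_j=0$ means that $\kappa_j$ is $1/\nu$ or $1-1/\nu$.
\end{proof}

\begin{remark}
The value $1/\nu$ is the one seen in nodal quartics. A general quartic containing a linear $\PP^{h+1}$ has $3^{h+1}$ nodes, and the linear space gives a relation $C$ with all coefficients $\pm1$. An $h$-plane in a smooth quartic of dimension $2h$ has self-intersection $(1-(-3)^{h+1})/4$, from which $\kappa(C,C)=3^{h+1}/4$. As a check on the signs, take $s=6$, $M=32$ and all $\kappa_j=1/4$. Then \eqref{first} gives $B_{jk}=-1/2$, and both sides of \eqref{second} equal $-1/4$.
\end{remark}

\vspace{2mm}

None of the three values in Corollary \ref{values} is an integer, and it remains to set this against \eqref{integrality}. We do so by bounding the dimension of a self-orthogonal code. Codes were used in this way for nodal surfaces by Beauville \cite{Beauville-codes}, and a rank inequality of the same kind appears in Seidel's results in positive characteristic \cite{Seidel}.

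\begin{theorem}\label{main}
Let $X$ be a smooth quartic hypersurface, a double cover of projective space branched in a smooth sextic, or a smooth complete intersection of type $(2,3)$ or $(2,2,2)$. Give $X$ any K\"ahler form, and suppose it has complex dimension $n\ge6$. Then $X$ contains at most $8b_n(X)+26$ pairwise disjoint Lagrangian spheres.
\end{theorem}

\begin{proof}
For even $n$, the spheres are independent in homology. Let $n$ be odd, and rescale the form to have class $H$. Let $c$ be one of the values in Corollary \ref{values}, and $S\subset I_0$ the set of indices with $\kappa_j=c$. The integer vectors in $R'$ which are supported in $S$ and killed by $\lambda$ form a primitive sublattice $V\subset\Z^S$, of rank at least $|S|-g-2$. On $V$, the form $\kappa$ is integral by \eqref{integrality}, and equals $c\,\delta$ by Lemma \ref{diagonal}.

Let $p$ be a prime dividing the denominator of $c$. Then $V/pV\subset\mathbb F_p^S$ is orthogonal to itself for the standard form, so has dimension at most $|S|/2$. Hence $|S|\le2g+4$. Adding over the three values,
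$$N\le 10(g+1)+|I_0|\le 10(g+1)+4+3(2g+4)=16g+26\le 8b_n(X)+26.\qedhere$$
\end{proof}

Seidel's bound applies to the Milnor fibers of singularities whose Hessian has rank at least three \cite{Seidel}. We can now add many with Hessian of rank zero or one.

\begin{corollary}
Let $n\ge6$, and let $F(z_0,\dots,z_n)$ have an isolated singularity at the origin. Suppose that $F$ is a polynomial of degree at most four, or that $F=z_0^2+F'(z_1,\dots,z_n)$ with $F'$ a polynomial of degree at most six. Then the number of pairwise disjoint Lagrangian spheres in the completed Milnor fiber of $F$ is bounded in terms of $n$.
\end{corollary}

\begin{proof}
A small generic perturbation of the equation $F=\epsilon$ defines an affine chart of a smooth quartic, or of a smooth double sextic. The part of this chart in a Milnor ball is a Liouville domain for the restriction of a K\"ahler form. It is deformation equivalent to the Milnor fiber, so has the same completion. The Liouville flow moves any finite collection of spheres into this domain.
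\end{proof}

\begin{remark}
We have not tried to optimize the constants. The proof does not cover $n=3$ or $n=5$: there the $y_i$ have weight at least $n-3$, and invariants with a single insertion from $P$ are no longer forced to vanish. Nor does it say anything about hypersurfaces of higher degree.
\end{remark}

Finally, by the classification of Mukai \cite{Mukai,Mella}, every Fano manifold of dimension $n\ge11$ and index $n-2$ is deformation equivalent to a member of one of our four families. Thus the bound holds for all of them.

\end{document}
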